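# Finite thermal conductivity in a deterministic momentum-conserving lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a 1d Hamiltonian lattice can conserve momentum and still conduct heat normally. The lattice is the chain of coupled rotators, given two transverse coordinates per site and an arbitrarily sparse set of thin hard walls in the pair potential. It has no on-site potential and no noise. At every temperature, the Green–Kubo conductivity stays between two positive constants as first the length and then the time diverge. The Fourier modes of energy and angular momentum evolve on the diffusive time scale. Phase jumps enter the proof through an exact identity for the current, and the momentum diffusivity obeys Arrhenius bounds.

---

Whether Hamilton's equations alone can produce diffusive heat transport is an old question. In 1d the standard testing ground is the class

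$$H=\sum_j \frac{|\mathbf p_j|^2}{2}+\sum_i V(\mathbf q_{i+1}-\mathbf q_i), \tag{1}$$

whose members conserve momentum. For confining potentials, simulations and hydrodynamic theories give a divergent conductivity $\kappa$ [1].

Giardinà, Livi, Politi and Vassalli [2], and also Gendelman and Savin [3], found numerically that the rotator chain, $V=1-\cos r$, is an exception. Ref. [2] attributed its finite conductivity to jumps over the potential barrier. Fluctuating hydrodynamics later explained the effect by the loss of the conserved stretch [4], and the macroscopic equations have been derived formally [5]. These arguments are not proofs.

The rigorous examples of finite conductivity with momentum conservation involve noise. They include harmonic chains in which the noise destroys the stretch [6] and noisy non-acoustic chains [7]. The models of Ref. [8] are solvable in a stochastic high-temperature limit. For deterministic interacting chains, results have been obtained in limits of weak coupling, fast forcing or rare collisions, without momentum conservation [9]. To our knowledge, no Hamiltonian of the form (1) has been proved to have a finite, nonzero conductivity.

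In this Letter we give such a proof for a sparse modification of the rotator chain with three-component $\mathbf q_j$. The unmodified scalar chain is not covered.

Several ingredients are borrowed. The walls imitate the momentum exchanges of Ref. [10], and a frozen pattern replaces the noise, as in Kac's ring [11]. We use forward and backward martingales [12] and a corrector in the spirit of Ref. [13]. The idea of combining the Liouville operator with permutations of the momenta goes back to Ref. [14].

### A. The rotator model with walls

Site $j=1,\dots,N$ carries an angle $q_j\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and a transverse displacement $x_j\in\mathbb R^2$. The conjugate momenta are $p_j$ and $u_j$. The ends are free, $r_i=q_{i+1}-q_i$, and

$$H=\sum_{j=1}^N\frac{p_j^2+|u_j|^2}{2}+\sum_{i=1}^{N-1}V(r_i,x_{i+1}-x_i),\qquad
V(r,x)=\begin{cases}+\infty,& r=s(x),\\ v(r),&\text{otherwise.}\end{cases} \tag{2}$$

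Here $v$ is any smooth periodic function with minimum $0$ and maximum $\Delta$. The rotator potential $v=1-\cos r$ has $\Delta=2$.

The *pattern* $s:\mathbb R^2\to\mathbb T\cup\{\emptyset\}$ is obtained as follows. Fix $\theta\in(0,1)$, as small as desired. Two independent unit-rate Poisson processes, one on each axis, cut the plane into rectangles. Each rectangle receives an independent *mark* with law $\nu$: it is $\emptyset$ (no wall) with probability $1-\theta$, and a uniform angle otherwise. The pattern is drawn once. All bonds then have the same time-independent potential $V$.

The walls are flat, have zero thickness, and are normal to $r$. An elastic collision on bond $i$ therefore exchanges $p_i$ and $p_{i+1}$ and leaves the $u_j$ unchanged. As usual for billiards [15], almost every trajectory has finitely many collisions in a finite time, all transversal, non-simultaneous and away from the rims of the walls.

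In thermal averages $\langle\cdot\rangle$, the variables $r,p,u$ have the Gibbs law at temperature $T$. The potential does not confine the offsets $x_{i+1}-x_i$. We take them independent and uniform in $[-L,L]^2$ and let $L\to\infty$ first. For a periodic potential this prescription gives the ordinary canonical average.

Let $e_j=p_j^2/2+v(r_j)$, with no potential term for $j=N$. We omit the constant $|u_j|^2/2$, which does not affect energy increments. For a real profile $f$, put

$$M_f=\sum_j f_je_j\qquad\text{or}\qquad M_f=\sum_jf_jp_j .$$

Write $\nabla f_i=f_{i+1}-f_i$, with $\nabla f_0=\nabla f_N=0$, and $\nabla^2f_j=\nabla f_j-\nabla f_{j-1}$. The Euclidean norm is $|\cdot|$.

**Theorem.** *For almost every pattern and every $T>0$ there are constants $c,C>0$, depending only on $v,\theta,T$, such that for all $N$, all non-constant $f$ and both choices of $M_f$,*

$$\big\langle[M_f(t)-M_f(0)]^2\big\rangle\le C(1+t)|\nabla f|^2\qquad\text{for } t\ge0, \tag{3}$$

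$$\big\langle[M_f(t)-M_f(0)]^2\big\rangle\ge c\,t\,|\nabla f|^2\qquad\text{for } 1\le t\le c\,\frac{|\nabla f|^2}{|\nabla^2f|^2}. \tag{4}$$

For $f_j=j$, the increment of $M_f=\sum_j je_j$ is the time integral of the total heat current, collisions included. The Green–Kubo conductivity, in its Einstein–Helfand form [16], thus satisfies

$$c\le\kappa_N(t):=\frac{\langle[M_f(t)-M_f(0)]^2\rangle}{2T^2Nt}\le C\qquad\text{for }1\le t\le cN. \tag{5}$$

The same bounds hold for the momentum diffusivity $D_N(t)$, defined with $\sum_jjp_j$ and with $T$ in place of $T^2$.

### B. Analysis of the thermal conductivity

We now prove the theorem. Constants may change from line to line but never depend on $N$, $f$ or $t$. We write $\|\cdot\|$ for the equilibrium $L^2$ norm. Smooth functions are understood to have polynomially bounded derivatives.

*1. The marks seen by the bonds.* Bond $i$ sees the mark $s_i(t)=s(x_{i+1}(t)-x_i(t))$. Its offset moves on a straight line with velocity $(w_1,w_2)=u_{i+1}-u_i$ and never re-enters a rectangle. In a random pattern, $s_i$ is therefore replaced by a fresh sample of $\nu$ at Poisson times of rate $\gamma_i=|w_1|+|w_2|$. Since $(w_1,w_2)$ is a two-dimensional Gaussian,

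$$\langle\gamma_i\rangle\propto T^{1/2}\quad\text{and}\quad\langle1/\gamma_i\rangle\propto T^{-1/2}\quad\text{are finite.} \tag{6}$$

The law of the pattern is translation invariant and mixing along the diagonal. By the ergodic theorem, almost every fixed pattern, seen from a uniform point of $[-L,L]^2$, converges in law to the random pattern as $L\to\infty$. The offsets are independent, so different bonds see independent copies in the limit.

For almost all data, the trajectory up to time $t$ depends continuously on the finitely many marks and replacement times involved. Also, $|M_f|$ is bounded by a multiple of the conserved quantity $1+H$. Hence the averages in the theorem exist and can be computed with independent processes $s_i$, given $u$. One exceptional set of patterns serves for all $N,T,t,f$.

Put $X=(r,p)$. For any history of the marks, the evolution preserves the Gibbs law of $X$. Therefore $(X,s)$ is stationary, and for each $t$ the state $X(t)$ is independent of the whole history of the marks.

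*2. Forward and backward martingales.* Between collisions, $X$ follows the Liouville operator of the ordinary rotator chain,

$$A=\sum_j\big(p_j\partial_{q_j}+F_j\partial_{p_j}\big),\qquad \partial_{q_j}=\partial_{r_{j-1}}-\partial_{r_j},\quad F_j=v'(r_j)-v'(r_{j-1}),$$

where terms with $r_0$ or $r_N$ are absent. Call $G(X,s)$ *admissible* if it is smooth in $X$ up to each side of the walls $r_i=s_i$, and has the same value just before and just after every collision.

Let $E_i$ be the average over $s_i$, and $E$ the average over all marks. With $AG$ computed off the walls, define

$$d_iG=G-E_iG,\qquad \bar AG=E[AG].$$

**Lemma 1.** *For admissible $G$,*

$$G(t)-G(0)=\int_0^t\bar AG\,d\tau+Z_{\rm f}+Z_{\rm b}. \tag{7}$$

*The term $Z_{\rm f}$ has zero mean given $X(0)$, the term $Z_{\rm b}$ has zero mean given $X(t)$, and*

$$\|Z_{\rm f}\|^2,\ \|Z_{\rm b}\|^2\le2t\sum_i\Big(\langle\gamma_i\rangle\|d_iG\|^2+\langle\gamma_i^{-1}\rangle\|d_iAG\|^2\Big). \tag{8}$$

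*Proof.* Condition on $u$. Given functions $h_i$ with $E_ih_i=0$, define

$$Z^\pm[h]=\sum_i\sum_\tau h_i\big(X(\tau),s(\tau\pm)\big),\qquad Z^0[h]=Z^-[h]-\sum_i\gamma_i\int_0^th_i\,d\tau,$$

where the inner sum runs over the replacement times of $s_i$ in $[0,t]$.

The sum $Z^+$ is a forward martingale, because each new mark is independent of the past. So is $Z^0$, which is a compensated Poisson sum. By step 1, the discarded mark $s_i(\tau-)$ is independent of $X(\tau)$, $s(\tau+)$ and the later history of the marks. These determine the future, so $Z^-$ is a backward martingale. Each of the three has second moment $t\sum_i\gamma_i\|h_i\|^2$.

The increment of $G$ is $\int_0^t AG\,d\tau$ plus the jumps at the replacement times. The jumps add up to $Z^+[dG]-Z^-[dG]$. With $h_i=E_1\cdots E_{i-1}d_iAG$, we have

$$AG-\bar AG=\sum_ih_i,\qquad\int_0^t\sum_ih_i\,d\tau=Z^-[h/\gamma]-Z^0[h/\gamma].$$

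Set $Z_{\rm f}=Z^+[dG]-Z^0[h/\gamma]$ and $Z_{\rm b}=Z^-[h/\gamma]-Z^-[dG]$. To obtain (8), use $\|h_i\|\le\|d_iAG\|$ and average over $u$. ∎

Call a family $(g_b)$, indexed by the bonds, *localized* if $g_b=\sum_{n\ge1}g_{b,n}$, where $g_{b,n}$ depends only on variables within distance $Cn$ of $b$ and

$$\|g_{b,n}\|\le Cn^C\rho^n,$$

with $\rho<1$ independent of $N$ and $b$. For such a family, $g=\sum_b\nabla f_b\,g_b$ satisfies

$$\operatorname{Var}g+\sum_i\|d_ig\|^2\le C(1-\rho)^{-C}|\nabla f|^2. \tag{9}$$

Indeed, let $g^{(i)}$ be the average of $g$ over $(r_i,p_i,s_i)$. Then

$$\|d_ig\|\le\|g-g^{(i)}\|\le\sum_b|\nabla f_b|\sum_{n\ge|i-b|/C}Cn^C\rho^n .$$

The Efron–Stein inequality [17] gives $\operatorname{Var}g\le\sum_i\|g-g^{(i)}\|^2$, and Young's convolution inequality gives (9).

The plan is to correct $M_f$ by localized terms until it is admissible and almost annihilated by $\bar A$.

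*3. Two kinds of admissible functions.* Let $\xi_i=\mathbf 1\{s_i\ne\emptyset\}$ and $\chi_i=(1-\xi_i)/(1-\theta)$, with $\chi_0=\chi_N=1$. Let $P_i$ be the Gaussian average over $p_i$ and $p_{i+1}$. Define the commuting operators

$$\mathcal L_i=P_i+\chi_i(1-P_i),\qquad\mathcal L=\prod_i\mathcal L_i .$$

Let $U(X)$ be smooth. If bond $i$ has a wall, $\mathcal LU$ does not depend on $p_i$ or $p_{i+1}$, so $\mathcal LU$ is admissible. The mark average of $\mathcal L$ is the identity, and hence

$$\bar A\,\mathcal LU=AU. \tag{10}$$

Next let $\varphi$ be the periodic sawtooth, $\varphi(r)=r-\pi$ on $(0,2\pi)$. For $U$ symmetric in $p_i,p_{i+1}$, put

$$\mathcal M_iU=\theta^{-1}\xi_i\,\varphi(r_i-s_i)\,\chi_{i-1}\chi_{i+1}\prod_{|j-i|\ge2}\mathcal L_j\,U .$$

This function is also admissible. In a collision on bond $i$, the angle stays on the same side of the wall, and the function is symmetric in the exchanged momenta. It vanishes if bond $i\pm1$ has a wall. The factors $\mathcal L_j$ take care of the other bonds. Since $\varphi'=1$ and $\varphi$ has zero mean,

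$$\bar A\,\mathcal M_iU=(p_{i+1}-p_i)\,U. \tag{11}$$

Let a permutation $\sigma$ act on functions by the substitution $p_j\to p_{\sigma(j)}$. Then

$$A_\sigma:=\sigma A\sigma^{-1}=\sum_j\big(p_{\sigma(j)}\partial_{q_j}+F_j\partial_{p_{\sigma(j)}}\big).$$

Write $\sigma=\tau_1\cdots\tau_z$, where $\tau_l$ exchanges $p_{i_l}$ and $p_{i_l+1}$. For smooth $w$, the divided difference

$$U_l=\frac{(\tau_l-1)\,\tau_{l+1}\cdots\tau_z\,A\sigma^{-1}w}{p_{i_l+1}-p_{i_l}}$$

is smooth and symmetric in these two momenta. The identity $\sigma-1=\sum_l(\tau_l-1)\tau_{l+1}\cdots\tau_z$, together with (10) and (11), gives

$$A_\sigma w=\bar A\Big[\mathcal L\sigma^{-1}w+\sum_l\mathcal M_{i_l}U_l\Big]. \tag{12}$$

*4. The current as a sum over phase jumps.* Let $a(p)=p^2/2$ in the energy case and $a(p)=p$ in the momentum case. Correspondingly, let $Q_b$ be $\sum_{j>b}e_j$ or $\sum_{j>b}p_j$. Between collisions, the current through bond $b$ is

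$$J_b=AQ_b=-a'(p_{b+1})\,v'(r_b).$$

Suppose $b\le N/2$. For $b>N/2$ the same construction is made to the left of $b$. For $1\le n\le n_0=\lfloor N/8\rfloor$, put $m=2n-1$ and

$$y_n=p_{b+2n}-p_{b+2n+1},\qquad\mathcal E_n=\tfrac14y_n^2+v(r_{b+m})+v(r_{b+2m}).$$

Because $m$ is odd, different $\mathcal E_n$ share no variable. None of them contains $r_b$ or $p_{b+1}$.

For $j=b+1,\dots,b+m$, choose a permutation $\sigma_j$ of $\{b+1,\dots,b+4n\}$ that sends $j$ to $b+2n$ and $j+m$ to $b+2n+1$. Let $\sigma_j'$ be the same permutation with these two images interchanged. With $\partial^{(n)}=\partial_{p_{b+2n}}-\partial_{p_{b+2n+1}}$,

$$A_{\sigma_j}-A_{\sigma_j'}=y_n(\partial_{q_j}-\partial_{q_{j+m}})+(F_j-F_{j+m})\,\partial^{(n)} .$$

The sum over $j$ telescopes to

$$B_n=y_n\big(\partial_{r_b}-2\partial_{r_{b+m}}+\partial_{r_{b+2m}}\big)-\big[v'(r_b)-2v'(r_{b+m})+v'(r_{b+2m})\big]\partial^{(n)}. \tag{13}$$

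This vector field turns two adjacent blocks of rotators in opposite directions, drawing on the kinetic energy $y_n^2/4$. Direct differentiation gives

$$B_n\mathcal E_n=-y_nv'(r_b).$$

Choose a smooth nondecreasing function $\zeta$, equal to $0$ below $2\Delta+1$ and to $1$ above $2\Delta+2$. It selects the states with enough energy to carry bonds $b+m$ and $b+2m$ over their barriers. Since $v\le\Delta$, the function $\zeta(\mathcal E_n)$ vanishes near $y_n=0$, so $\operatorname{sgn}(y_n)\zeta(\mathcal E_n)$ is smooth. This is the point at which the finite barrier is essential.

With $\varepsilon>0$ to be fixed below, define

$$\Phi_n=|y_n|\zeta'(\mathcal E_n),\qquad\Pi_n=\prod_{l=1}^n(1-\varepsilon\Phi_l),\qquad w_n=\varepsilon\,a'(p_{b+1})\,\Pi_{n-1}\operatorname{sgn}(y_n)\zeta(\mathcal E_n).$$

The operator $B_n$ annihilates $a'(p_{b+1})\Pi_{n-1}$. Hence $B_nw_n=\varepsilon\Phi_n\Pi_{n-1}J_b=(\Pi_{n-1}-\Pi_n)J_b$, and we obtain the exact identity

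$$J_b=\sum_{n=1}^{n_0}B_nw_n+\Pi_{n_0}J_b. \tag{14}$$

Applying (12) to each of the $2m$ operators that make up $B_n$ gives an explicit admissible function $W_{b,n}$ with $\bar AW_{b,n}=B_nw_n$. Each permutation needs at most $Cn^2$ adjacent exchanges. Both $W_{b,n}$ and $AW_{b,n}$ depend only on variables within distance $Cn$ of $b$.

**Lemma 2.** *For suitable $\varepsilon>0$ and $\rho<1$,*

$$\|W_{b,n}\|+\|AW_{b,n}\|\le Cn^C\rho^n,\qquad\|\Pi_{n_0}J_b\|\le C\rho^{n_0}.$$

*Proof.* At fixed $r$, use the orthogonal decomposition $U=\sum_SU_S$ of Ref. [17]. Here $U_S$ depends only on the momenta in $S$ and has zero mean in each of them. Let $\|\cdot\|_p$ be the Gaussian $L^2$ norm, and put

$$\|U\|_*^2=\sup_r\sum_S\Lambda^{|S|}\|U_S\|_p^2,\qquad\Lambda=(1-\theta)^{-4}.$$

This norm is invariant under permutations of the momenta. It is submultiplicative on functions of disjoint sets of momenta. For a function of $l$ momenta it is at most $\Lambda^{l/2}\sup_r\|U\|_p$.

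Let $\mathcal L'$ be any product of distinct $\mathcal L_i$. It multiplies $U_S$ by at most $2|S|$ factors $\chi_i$, so $\|\mathcal L'U\|\le\|U\|_*$. The derivative $\partial_{q_j}$ commutes with $\mathcal L'$. The derivative $\partial_{p_j}$ commutes with $\mathcal L_i$ unless $j\in\{i,i+1\}$, in which case $\partial_{p_j}\mathcal L_i=\chi_i\partial_{p_j}$. Gaussian integration by parts gives $\|p_jh\|^2\le2T\|h\|^2+4T^2\|\partial_{p_j}h\|^2$. Consequently

$$\|A\mathcal L'U\|\le C\sum_j\big(\|\partial_{q_j}U\|_*+\|\partial_{p_j}U\|_*+\|\partial_{p_j}\partial_{q_j}U\|_*\big). \tag{15}$$

The same bound holds for $\|\mathcal M_iU\|+\|A\mathcal M_iU\|$ after adding $C\|U\|_*$ on the right.

Now consider one factor $1-\varepsilon\Phi_l$. The function $\Phi_l$ is nonnegative and smooth, and has compact support in $y_l$. The variable $y_l$ is Gaussian with variance $2T$. Writing $\mathcal V\in[0,2\Delta]$ for the potential part of $\mathcal E_l$, the momentum average of $\Phi_l$ is

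$$\bar\Phi=\frac{2}{\sqrt{\pi T}}\int\zeta'(\mathcal E)\,e^{-(\mathcal E-\mathcal V)/T}d\mathcal E\ \ge\ \alpha:=\frac{2\,e^{-(2\Delta+2)/T}}{\sqrt{\pi T}}. \tag{16}$$

Take $\varepsilon=1/(\Lambda^2\max\Phi_l)$, which does not depend on $l$ or $T$. Then

$$\|1-\varepsilon\Phi_l\|_*^2\le\sup_r\big(1-2\varepsilon\bar\Phi+\Lambda^2\varepsilon^2\,\bar\Phi\max\Phi_l\big)\le1-\varepsilon\alpha .$$

Set $\rho^2=\max(1-\varepsilon\alpha,\theta)$. Submultiplicativity gives the bound on $\Pi_{n_0}J_b$.

It remains to bound the $*$-norms required by (12) and (15). There are at most $Cn^C$ of them. Each concerns a function obtained from $w_n$ by permutations of momenta, at most one application of $A$, at most one divided difference, and at most two further derivatives.

Every variable occurs in at most one factor $1-\varepsilon\Phi_l$. A derivative in one variable, or a multiplication by one momentum, thus affects at most one such factor. A divided difference affects at most two, and is an integral of a first derivative of the affected part.

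Each function is therefore a sum of at most $Cn^C$ products. Each product contains at least $n-C$ intact factors $1-\varepsilon\Phi_l$, with relabelled momenta. The remaining factor depends on at most $C$ other momenta and is bounded by a fixed polynomial in them, uniformly in the angles. Such a product has $*$-norm at most $C\rho^{n-C}$. ∎

*5. The upper bound.* The collisional current is removed with

$$K_b=\sum_{j>b}\xi_b\xi_{b+1}\cdots\xi_{j-1}\,a(p_j).$$

If bond $i$ has a wall, $a(p_i)$ and $a(p_{i+1})$ have equal coefficients in $Q_b-K_b$. This difference is therefore admissible. Moreover, $\bar AK_b=A\,EK_b=\bar A\,\mathcal LEK_b$ by (10). Put

$$g_b=K_b-\mathcal LEK_b+\sum_{n=1}^{n_0}W_{b,n}.$$

Then $Q_b-g_b$ is admissible, and (14) gives

$$\bar A(Q_b-g_b)=\Pi_{n_0}J_b .$$

The $j$-th terms of $K_b$ and $\mathcal LEK_b$, and their images under $A$, have norm at most $C\theta^{(j-b)/2}$. Together with Lemma 2, this shows that the families $g_b$ and $A(Q_b-g_b)$ are localized.

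Up to a conserved quantity, $M_f=\sum_b\nabla f_b\,Q_b$. Apply Lemma 1 to $G=\sum_b\nabla f_b(Q_b-g_b)$. Inequality (9) bounds both martingales and the increment of $\sum_b\nabla f_b\,g_b$. We obtain

$$\|M_f(t)-M_f(0)\|\le C\big(1+\sqrt t+t\sqrt N\rho^{n_0}\big)|\nabla f|. \tag{17}$$

This proves (3) for $t\le N^2$. For $t\ge N^2$, subtract from $f$ its mean $\bar f$, which does not change the increment. Stationarity then bounds the left side of (3) by $C|f-\bar f|^2\le CN^2|\nabla f|^2$.

*6. The lower bound.* Now let

$$g=\sum_i\nabla f_i\,\mathcal M_i\!\left[\frac{a(p_{i+1})-a(p_i)}{p_{i+1}-p_i}\right],\qquad Y=\bar Ag=-\sum_j\nabla^2f_j\,a(p_j),$$

where the last equality follows from (11). Write $M=M_f$, $\delta M=M(t)-M(0)$ and $a_2=\operatorname{Var}a(p)>0$. Then

$$\langle Y\rangle=0,\qquad\langle MY\rangle=a_2|\nabla f|^2,\qquad\|Y\|^2=a_2|\nabla^2f|^2 .$$

Apply (7) to $g$ and multiply by $M(0)+M(t)$. Using $\langle M(0)Z_{\rm f}\rangle=\langle M(t)Z_{\rm b}\rangle=0$ and stationarity, we find

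$$\int_0^t\big\langle[M(0)+M(t)]\,Y(\tau)\big\rangle\,d\tau=\big\langle\delta M\,[Z_{\rm b}-Z_{\rm f}-g(0)-g(t)]\big\rangle .$$

In the integrand, replace both $M(0)$ and $M(t)$ by $M(\tau)$. This gives $2a_2|\nabla f|^2$. By (3), for $t\ge1$ the error is at most $C\sqrt t\,|\nabla f|\,|\nabla^2f|$. In the time range of (4), with $c$ small enough, the integrand is thus at least $a_2|\nabla f|^2$. Hence

$$a_2t\,|\nabla f|^2\le\|\delta M\|\Big(\|Z_{\rm f}\|+\|Z_{\rm b}\|+2\sqrt{\operatorname{Var}g}\Big). \tag{18}$$

The summands of $g$ and $Ag$ have finite range. By (8) and (9), the bracket is at most $C\sqrt t\,|\nabla f|$. This proves (4) and completes the proof of the theorem. ∎

### C. Relaxation of the Fourier modes

Take $f_j=\cos[k(j-\frac12)]$, where $k\in(0,\pi)$ is a multiple of $\pi/N$. With $\omega=2\sin(k/2)$, we have $|\nabla f|=\omega|f|$ and $|\nabla^2f|=\omega^2|f|$. The variance of $M_f$ is of order $|f|^2$. The normalized autocorrelation $C_k(t)$ of an energy or momentum mode therefore obeys

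$$c\,k^2t\le1-C_k(t)\le C\,k^2t\qquad\text{for }1\le t\le c/k^2, \tag{19}$$

uniformly in $N$. A mode thus loses a fixed small fraction of its correlation in a time of order exactly $k^{-2}$. Sound oscillations, which would appear at times of order $1/k$, are excluded as $k\to0$. This is the scaling of the line widths observed in Ref. [2].

### D. Temperature dependence of the transport coefficients

Let $\kappa_\pm$ and $D_\pm$ be the upper and lower limits of $\kappa_N(t)$ and $D_N(t)$ as $N\to\infty$ and then $t\to\infty$.

For $T\le1$, the constant $C$ in Lemma 2 can be taken independent of $T$. By (16), $1-\rho\ge c\,e^{-(2\Delta+2)/T}$. Inserting this and (6) into (8) and (9) gives

$$\kappa_+,\ D_+\le e^{C/T}\qquad(T\le1), \tag{20}$$

with $C$ depending only on $v$ and $\theta$.

For the momentum there is also a lower Arrhenius bound. Fix $\eta>0$. Choose a smooth periodic $\psi$ with mean $1$ over the circle, supported where $v>\Delta-\eta$. Let $R$ be a periodic primitive of $1-\psi$. In step 6, take $f_j=j$ and replace $g$ by the admissible function

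$$g=\sum_i\big[R(r_i)+\mathcal M_i\psi(r_i)\big].$$

By (11), $\bar Ag=\sum_i(p_{i+1}-p_i)$ is the same $Y$ as before, so (18) still holds.

Only the terms containing $\psi$ depend on the marks. They are supported on events of probability at most $C_\eta e^{-(\Delta-2\eta)/T}$. Thus (6) and (8) give

$$\|Z_{\rm f}\|^2,\ \|Z_{\rm b}\|^2\le C_\eta T^{-1/2}e^{-(\Delta-2\eta)/T}Nt,$$

while $\operatorname{Var}g\le C_\eta N$. From (18), $D_-\ge c_\eta T^{3/2}e^{(\Delta-2\eta)/T}$. Since $\eta$ is arbitrary,

$$\liminf_{T\to0}\,T\ln D_-\ge\Delta. \tag{21}$$

For the cosine potential $\Delta=2$, which is the activation energy measured in Ref. [2] for the time between phase jumps. We have not proved a corresponding lower Arrhenius bound for $\kappa$.

### E. Scope of the result

No symmetry of $v$ was used, so one may also take the asymmetric periodic potential of Ref. [2]. The double-well potential studied there is not covered, because it is unbounded and the cutoff $\zeta$ of step 4 does not exist.

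The walls occupy a set of zero volume, and the equilibrium law of $(r,p)$ is exactly that of the ordinary rotator chain. They are nevertheless essential to the proof, and the constants degenerate as $\theta\to0$. So is the aperiodic pattern: the free transverse motion reads it and supplies the decorrelation used in Lemma 1. The transverse kinetic energies are conserved site by site and carry no heat.

The theorem gives $0<\kappa_-\le\kappa_+<\infty$. It does not show that $\kappa_-=\kappa_+$, and it does not treat the steady state between thermostats.

In conclusion, a translation-invariant, nearest-neighbour Hamiltonian chain without on-site potential can transport energy diffusively at every temperature. Momentum conservation in one dimension therefore does not force a divergent conductivity, even for deterministic dynamics. Identity (14) gives a precise form to the role of phase jumps proposed in Ref. [2]. Removing the walls remains an open problem.
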